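\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{theo}{Theorem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bj}{\mathbf{j}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
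\DeclareMathOperator{\Coh}{Coh}

\title[Hernandez-Leclerc categories and exceptional bundles]
{Hernandez-Leclerc categories and exceptional bundles on cominuscule varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X=G/P$ be a cominuscule flag variety. We show that the action of
$\g=\mathrm{Lie}\,G$ on the Ext groups between exceptional bundles on $X$
extends canonically to the Yangian $Y(\g)$. For every Dynkin quiver $Q$, and
more generally every Q-datum, we construct a full strong exceptional collection
of vector bundles on $X$ whose Hom spaces are simple objects of
Hernandez-Leclerc's category $\Cc_Q$. The braid symmetries of
Kashiwara-Kim-Oh-Park are realized by mutations, and all the mutated collections
are again strong, with simple Hom spaces. The proof is the same in all types.
It rests on a Borel-Weil type classification of Yangian-equivariant bundles.
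\end{abstract}

\maketitle

\section*{Introduction}

\subsection{}
Let $\g$ be a complex simple Lie algebra. If $\g$ is simply laced and $Q$ is an
orientation of its Dynkin diagram, Hernandez-Leclerc~\cite{HL} defined a monoidal
category $\Cc_Q$ of $U_q(L\g)$-modules which categorifies the coordinate ring of
a maximal unipotent group. Kang-Kashiwara-Kim~\cite{KKK} constructed a Schur-Weyl
duality functor from modules over quiver Hecke algebras to $\Cc_Q$, and
Fujita~\cite{Fuj} proved that it is an equivalence. For general $\g$, the quiver
is replaced by a Q-datum~\cite{FO} on the diagram of a simply laced Lie algebra
$\sg$, the unfolding of $\g$, and the equivalence is due to Naoi~\cite{Nao}.

These theorems determine $\Cc_Q$ as an abstract monoidal category. They do not see
the vector spaces underlying its objects. For instance, types $\mathrm{B}_n$ and
$\mathrm{A}_{2n-1}$ give the same category with different dimensions. We show that
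these vector spaces, together with the intertwiners between their tensor products,
describe the derived category of a flag variety. We work with the Yangian
$Y=Y(\g)$, whose simple modules correspond to those of $U_q(L\g)$ by \cite{GTL},
and we keep the symbol $\Cc_Q$ for the corresponding category of $Y$-modules.

Let $X=G/P$ be cominuscule, i.e., an irreducible compact Hermitian symmetric space.
The node defining $X$ determines a minuscule representation $\sV$ of $\sg$:
\[
\begin{array}{l|c|c|c}
X & \g & \sg & \dim \sV\\ \hline
\text{Grassmannian } \mathrm{Gr}(k,n) & \mathrm{A}_{n-1} & \mathrm{A}_{n-1} & \binom{n}{k}\\
\text{quadric of dimension } 2n-1 & \mathrm{B}_n & \mathrm{A}_{2n-1} & 2n\\
\text{Lagrangian Grassmannian} & \mathrm{C}_n & \mathrm{D}_{n+1} & 2^n\\
\text{quadric of dimension } 2n-2 & \mathrm{D}_n & \mathrm{D}_n & 2n\\
\text{spinor variety} & \mathrm{D}_n & \mathrm{D}_n & 2^{n-1}\\
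\text{Cayley plane} & \mathrm{E}_6 & \mathrm{E}_6 & 27\\
\text{Freudenthal variety} & \mathrm{E}_7 & \mathrm{E}_7 & 56
\end{array}
\]
Let $\Lambda$ be the poset of weights of $\sV$. A sheaf $E$ is \emph{exceptional}
if $\End(E)=\C$ and $\Ext^{>0}(E,E)=0$. Our first result says that such sheaves
have a hidden symmetry.

\begin{theo}[= Theorem~\ref{Thm:lift}]\label{theo:lift}
Every exceptional sheaf on $X$ has a unique $Y$-equivariant structure. In
particular, for exceptional sheaves $E,F$, the $\g$-module $\Ext^k(E,F)$ is
canonically a $Y$-module, and the composition of morphisms is $Y$-linear.
\end{theo}

The ring $\C\otimes K(\Cc_Q)$ is the coordinate ring of a maximal unipotent group
$\sN$ of type $\sg$ (our identification is fixed in Subsection~\ref{Ssec:matrices}).
The matrix coefficients of $\sN$ on $\sV$ are called minors.

\begin{theo}[= Theorem~\ref{Thm:main} and Corollary~\ref{Cor:CQ}]\label{theo:main}
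Let $Q$ be any Q-datum for $\g$.
\begin{enumerate}
\item There is a full strong exceptional collection $(E_\mu)_{\mu\in\Lambda}$ of
homogeneous vector bundles on $X$ such that $\Hom(E_\mu,E_\nu)\neq0$ if and only if
$\mu\le\nu$. In this case $\Hom(E_\mu,E_\nu)$ is the simple object of $\Cc_Q$ whose
class is the $(\mu,\nu)$-minor.
\item This collection lies in a family of full strong exceptional collections of
vector bundles on which the braid group of $\sg$ acts simply transitively. The
generator $\sigma_i$ acts by mutating all the pairs $(E_{\mu-\alpha_i},E_\mu)$ at
once. In each of these collections, every nonzero Hom space is a simple $Y$-module.
Its class is obtained from the one in (1) by the corresponding braid symmetry of
\cite{KKOP3}.
\end{enumerate}
\end{theo}

Thus $D^b(\Coh X)$ is the derived category of an algebra made of simple objects of
$\Cc_Q$. Its quiver is the Hasse diagram of $\Lambda$, and its spaces of arrows are
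the fundamental modules from which the Schur-Weyl duality functor is built. In the
other direction, geometry gives information on modules. For $X=\PP^2$, the braid
orbit of a fundamental $Y(\mathfrak{sl}_3)$-module consists of modules whose
dimensions are exactly the Markov numbers multiplied by $3$
(Corollary~\ref{Cor:Markov}).

\subsection{}
The proof does not start from any known exceptional collection. The graded pieces
of the homogeneous coordinate ring of $X$ are Kirillov-Reshetikhin modules, and the
multiplication is $Y$-linear for suitable spectral parameters. This gives an abelian
category of $Y$-equivariant bundles, whose simple objects we classify.

\begin{theo}[= Theorem~\ref{Thm:BW}]\label{theo:BW}
The simple $Y$-equivariant bundles with integral spectral parameters are in bijection
with the dominant monomials having an infinite Kirillov-Reshetikhin tail. For such a
bundle $E$ and $k\gg0$, the $Y$-module $H^0(X,E(k))$ is simple, and its dominant
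monomial is a truncation of that of $E$.
\end{theo}

We then consider certain products of matrices over the Grothendieck ring, indexed
by positive braids, whose entries are simple classes or zero. By
Theorem~\ref{theo:BW}, their columns define bundles, and the relations between the
columns become short exact sequences. Higher Ext groups vanish by Serre's theorem
when the braid is very long. The vanishing descends to short braids because a
nonzero map to a simple module is surjective.

\subsection{Remark}
Full exceptional collections were found by Beilinson~\cite{Bei} on projective
spaces, by Kapranov~\cite{Kap} on Grassmannians and quadrics, and by
Faenzi-Manivel~\cite{FM} on the Cayley plane. Kuznetsov-Polishchuk~\cite{KP}
constructed collections of the expected length in classical types, and
Fonarev~\cite{Fon} proved their fullness on Lagrangian Grassmannians.
Samokhin-van der Kallen~\cite{SvdK} constructed full exceptional collections of
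complexes on every $G/P$. The point of Theorem~\ref{theo:main} is the Yangian
structure and the link with $\Cc_Q$; the existence of tilting bundles is a by-product.

Theorem~\ref{theo:lift} is a Yangian analog of the $G$-equivariance of exceptional
objects \cite[Lemma 2.2]{Pol}. For line bundles it comes down to Drinfeld's
evaluation modules~\cite{Dr}, which are studied geometrically in \cite{FKT}. The Hom
spaces in Kapranov's collection on a Grassmannian are skew Schur modules, which were
known to carry Yangian actions \cite{NT}. Infinite Kirillov-Reshetikhin tails go
back to Hernandez-Jimbo~\cite{HJ}. Our matrices are those used for braid varieties
\cite{CGGS}. The description of Kirillov-Reshetikhin classes as minors
(Lemma~\ref{Lem:KR}) appears in related forms in \cite{HL,FL}.

Our results say nothing about types $\mathrm{E}_8,\mathrm{F}_4,\mathrm{G}_2$, which
have no cominuscule variety. We also do not claim that $\Ext^k(E,F)$ is simple for
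arbitrary exceptional $E$ and $F$.

\subsection*{Organization}
Section~\ref{Sec:Y} describes the action of $Y$ on the coordinate ring of $X$.
Equivariant sheaves are introduced in Section~\ref{Sec:sheaves}, where
Theorem~\ref{theo:lift} is proved. Section~\ref{Sec:K} contains all the computations
in the Grothendieck ring. Theorems~\ref{theo:BW} and \ref{theo:main} are proved in
Sections~\ref{Sec:BW} and \ref{Sec:exc} respectively.

\subsection*{Convention}
The base field is $\C$, and $G$ is simply connected. A \emph{simple class} is the
class of a simple module in a Grothendieck ring. The transpose of a matrix $M$ is
$M^{\mathrm T}$.

\section{Yangians and cominuscule varieties}\label{Sec:Y}

In this section, we make the Yangian act on the coordinate ring of $X$.

\subsection{Yangians}
Normalize the invariant form on $\g$ so that long roots have square length $2$. Let
$\Omega=\sum_a x_a\otimes x^a$ be the Casimir tensor, written in dual bases, and let
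$h^\vee$ be the dual Coxeter number. Let $H$ be the algebra generated by $U(\g)$ and
elements $J(x)$, linear in $x\in\g$, subject to $[x,J(y)]=J([x,y])$. We filter it by
the degree in $J$. It is a Hopf algebra in which $\g$ is primitive and
\[
\Delta J(x)=J(x)\otimes1+1\otimes J(x)+\tfrac12[x\otimes1,\Omega],\qquad
SJ(x)=-J(x)+\tfrac{h^\vee}{2}x .
\]
Put $d=3$ if $\g=\mathfrak{sl}_2$ and $d=2$ otherwise. The \emph{Yangian} is the
quotient Hopf algebra $Y=H/(R)$, where $R$ is the $\mathrm{ad}\,\g$-stable span of
Drinfeld's relations \cite{Dr}, \cite[Section 12.1]{CP}. We need only two facts about
them. Each relation is a homogeneous Lie polynomial of degree $d$ in the $J(x)$, plus
terms of lower degree. Moreover $\mathrm{gr}\,Y=U(\g[u])$.

\begin{Lem}\label{Lem:prim}
The elements of $R$ are primitive in $H$, and $R^\g=0$.
\end{Lem}
\begin{proof}
The map from the free Lie algebra on the space $\g$ to $u\g[u]$ is bijective in
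degrees less than $d$. Hence $H_{<d}\to Y$ is injective. For $\rho\in R$, the element
$\Delta\rho-\rho\otimes1-1\otimes\rho$ has degree less than $d$ and vanishes in
$Y\otimes Y$, so it is zero. Taking top degree parts embeds $R$ in the degree $d$ part
of the free Lie algebra. This part is $\bigwedge^2\g$ if $d=2$, and the sum of the
simple $\mathfrak{sl}_2$-modules of dimensions $3$ and $5$ if $d=3$. It has no
invariants.
\end{proof}

For $a\in\C$ and a $Y$-module $L$, let $\tau_aL$ be the pullback of $L$ along
$J(x)\mapsto J(x)+ax$. If $\dim L<\infty$, let $L^*$ and ${}^*L$ be the duals defined
by $S$ and $S^{-1}$. Then $L^{**}\cong\tau_{-h^\vee}L$, and for finite-dimensional
modules we have
\begin{equation}\label{Eq:adj}
\Hom_Y(L\otimes M,N)\cong\Hom_Y(M,{}^*L\otimes N)\cong\Hom_Y(L,N\otimes M^*).
\end{equation}

\subsection{The coordinate ring}
Let $\Oo(1)$ be the ample generator of $\mathrm{Pic}\,X$, and let
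$A=\bigoplus_{k\ge0}H^0(X,\Oo(k))$. This is a domain generated in degree one. Its
degree $k$ part is the simple $\g$-module $V(k\omega)$, where $\omega$ is a cominuscule
fundamental weight. The corresponding simple root is long, and the element $h\in\g$
dual to $\omega$ defines a grading $\g=\g_{-1}\oplus\g_0\oplus\g_1$. For integers
$i\le j$ we put
\[
A_{ij}=\Hom(\Oo(i),\Oo(j))=V((j-i)\omega),\qquad
J(x)\text{ acting as }\tfrac{i+j}{2}\,x .
\]

\begin{Lem}\label{Lem:A}
Each $A_{ij}$ is a simple $Y$-module, and the multiplication
$A_{jk}\otimes A_{ij}\to A_{ik}$ is $Y$-linear.
\end{Lem}
\begin{proof}
The first assertion is due to Drinfeld \cite[Theorem 7]{Dr}. For $f,s\in A$ of degrees
$m,n$, we claim that
\begin{equation}\label{Eq:bivector}
\sum_a([x,x_a]f)(x^as)=m\,f\,(xs)-n\,(xf)\,s .
\end{equation}
By $G$-equivariance, it suffices to compare the coefficients of the highest weight
vector. Denote this coefficient by $\xi$. It is multiplicative, and
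$\xi(\g_{-1}f)=0$, and $\xi(yf)=m(h,y)\xi(f)$ for $y\in\g_0$. Choose the $x_a$
homogeneous. For $x\in\g_{-1}\oplus\g_0$, both sides of \eqref{Eq:bivector} are killed
by $\xi$. Let $x\in\g_1$. The terms with $x_a\in\g_1$ vanish. Those with $x_a\in\g_0$
give $n\,\xi([x,h]f)\xi(s)=-n\,\xi(xf)\xi(s)$. Those with $x_a\in\g_{-1}$ give
$m\,\xi(f)\xi(xs)$, since $(h,[x,x_a])=(x,x_a)$. This proves \eqref{Eq:bivector}.

Now take $m=k-j$ and $n=j-i$. The image of $J(x)(f\otimes s)$ in $A_{ik}$ is
\[
\tfrac{j+k-n}{2}(xf)s+\tfrac{i+j+m}{2}f(xs)=\tfrac{i+k}{2}\,x(fs). \qedhere
\]
\end{proof}

\section{Equivariant sheaves}\label{Sec:sheaves}

In this section, we define $Y$-equivariant sheaves and prove that exceptional sheaves
are equivariant.

\subsection{Definition and Ext groups}
We write $M_i$ for the part of degree $-i$ of a graded $A$-module $M$. Thus, if $M$ is
finitely generated with associated sheaf $E$, then $M_i=\Hom(\Oo(i),E)$ for $i\ll0$.
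The groups $\Hom_A$ and $\Ext_A$ are taken in the category of graded modules and
degree preserving maps.

\begin{Def}
An \emph{equivariant module} is a finitely generated graded $A$-module $M$ with a
$Y$-module structure on each $M_i$, such that the action maps
$M_j\otimes A_{ij}\to M_i$ are $Y$-linear. The category $\Coh^YX$ of
\emph{equivariant sheaves} is the quotient of the category of equivariant modules by
the Serre subcategory of finite-dimensional ones.
\end{Def}

There is an exact faithful functor $\Coh^YX\to\Coh X$. Its values are $G$-equivariant,
hence locally free. By considering ranks, we see that every object of $\Coh^YX$ has
finite length. The module $\bigoplus_{i\le n}A_{in}$ makes $\Oo(n)$ equivariant. For a
finite-dimensional $Y$-module $L$, we define $L\otimes E$ by
$(L\otimes M)_i=L\otimes M_i$. The first isomorphism in \eqref{Eq:adj} shows that
${}^*L\otimes-$ is right adjoint to $L\otimes-$ on $\Coh^YX$. Since
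$A_{i+n,j+n}=\tau_nA_{ij}$, the twist $E(n)$ is equivariant, with
\begin{equation}\label{Eq:twist}
M(n)_{i+n}=\tau_nM_i .
\end{equation}

\begin{Lem}\label{Lem:Ext}
Let $E,F\in\Coh^YX$. The groups $\Ext^k(E,F)$ of the underlying sheaves are $Y$-modules
with the following properties.
\begin{enumerate}
\item They are functorial on $\Coh^YX$, and the long exact sequences in both variables
are $Y$-linear. The composition $\Hom(F,F')\otimes\Hom(E,F)\to\Hom(E,F')$ is $Y$-linear.
\item $\Ext^k(E,L\otimes F)\cong L\otimes\Ext^k(E,F)$ and
$\Ext^k(L\otimes E,F)\cong\Ext^k(E,F)\otimes L^*$.
\item If $M$ represents $E$, then $\Hom(\Oo(i),E)\cong M_i$ as $Y$-modules for $i\ll0$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $M,N$ be equivariant modules. We let $y\in Y$ act on $\prod_i\Hom_\C(M_i,N_i)$ by
$y\varphi=\sum y_{(1)}\circ\varphi\circ S(y_{(2)})$. If $\varphi$ is $A$-linear, then
\[
(y\varphi)(ma)=\sum\bigl(y_{(1)}\varphi(S(y_{(4)})m)\bigr)\bigl(y_{(2)}S(y_{(3)})a\bigr)
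=(y\varphi)(m)\,a .
\]
So $\Hom_A(M,N)$ is a $Y$-module, and composition is $Y$-linear. Every equivariant
module $M$ is a quotient of a finite sum of the equivariant modules
$M_n\otimes\bigoplus_{i\le n}A_{in}$, which are free over $A$. Hence $\Hom_A(-,-)$ has a
right derived functor with values in complexes of $Y$-modules, computed by equivariant
$A$-free resolutions of the first argument. Its cohomology is $\Ext_A^k(M,N)$. Finally,
$\Ext^k(E,F)=\varinjlim_{n\to-\infty}\Ext^k_A(M_{\le n},N)$ by Serre's theorem (see
\cite[Proposition 7.2]{AZ}). The three properties hold for $\Ext_A$ by construction and
pass to the limit.
\end{proof}

\subsection{Exceptional sheaves}

\begin{Thm}\label{Thm:lift}
Let $E$ be a coherent sheaf on $X$ with $\End(E)=\C$ and $\Ext^1(E,E)=0$. Then $E$ has
a unique lift to $\Coh^YX$.
\end{Thm}
\begin{proof}
Fix $n\in\Z$ and put $M=\bigoplus_{i\le n}\Hom(\Oo(i),E)$. It suffices to show that $M$
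is an equivariant module in a unique way. We have $\End_A(M)=\C$. We also have
$\Ext^1_A(M,M)=0$. Indeed, the sheaf $F$ of a self-extension $N$ of $M$ is a split
extension, and $N=\bigoplus_{i\le n}\Hom(\Oo(i),F)$ by the five lemma.

Call a degree preserving map $c\colon M\otimes A\to M$ a cocycle if
$c(m,ab)=c(m,a)b+c(ma,b)$. The vanishing of $\Ext^1_A(M,M)$ means that every cocycle has
the form $c(m,a)=\theta(ma)-\theta(m)a$ for a degree preserving linear map
$\theta\colon M\to M$. The map $\theta$ is unique up to adding a scalar.

For $x\in\g$, the map $(m,a)\mapsto m(xa)$ is a cocycle. The resulting pairs
$(x,\theta)$ form a central extension of $\g$ by $\C$, which splits uniquely. So $M$
has a unique compatible action of $\g$. Next, Lemma~\ref{Lem:A} and the Leibniz rule
for $\g$ show that
\[
c_x(m,a)=m\,(J(x)a)+\tfrac12\sum_b([x,x_b]m)(x^ba)
\]
is a cocycle. Choose operators $J(x)$ on $M$, linear in $x$, with
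$J(x)(ma)=(J(x)m)a+c_x(m,a)$. They are unique up to adding an element of $\g^*$. Since
$c_x$ depends equivariantly on $x$, the operator $[y,J(x)]-J([y,x])$ is $A$-linear,
hence a scalar. These scalars form a $1$-cocycle $\g\to\g^*$. As
$H^0(\g,\g^*)=H^1(\g,\g^*)=0$, there is exactly one choice of $J$ for which they vanish.

Now $H$ acts on each $M_i$, and the maps $M_j\otimes A_{ij}\to M_i$ are $H$-linear. An
element of $R$ is primitive by Lemma~\ref{Lem:prim} and acts by zero on $A_{ij}$. So it
acts $A$-linearly on $M$. This gives a $\g$-linear map $R\to\End_A(M)=\C$, which is zero
because $R^\g=0$. Therefore the action factors through $Y$.
\end{proof}

\section{The Grothendieck ring}\label{Sec:K}

In this section, we recall the braid symmetries of the Grothendieck ring and use them to
construct matrices of simple classes.

\subsection{Hernandez-Leclerc categories}
We refer to \cite{HL,FO} and \cite[Section 6]{KKOP1} for this subsection. Let $\sI$ be
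the vertex set of the Dynkin diagram of $\sg$. We write $i\sim j$ for adjacent vertices.
Let $w_0$ be the longest element of the Weyl group of $\sg$, let $\ell$ be its length,
and define $i^*$ by $w_0\alpha_i=-\alpha_{i^*}$. The set $\sI$ maps onto the set of nodes
of $\g$. We fix a vertex $o\in\sI$ lying over the node of $\omega$. Put $r=1$ if $\g$ is
simply laced, and $r=2$ in types $\mathrm{B}$ and $\mathrm{C}$.

Fix a Q-datum $Q$ and an adapted reduced word $(i_1,\dots,i_\ell)$ of $w_0$. Extend it
to $(i_t)_{t\in\Z}$ by $i_{t+\ell}=i_t^*$. Then the fundamental modules of the
Hernandez-Leclerc category $\Cc_\Z$ are enumerated as $L(y_t)$, $t\in\Z$. The variable
$y_t$ has the node under $i_t$ and a spectral parameter $q^{p_t}$. We have
$p_{t+\ell}=p_t+rh^\vee$, and $p_t$ increases by $2r$ from one occurrence of $o$ to the
next. The simple objects of $\Cc_\Z$ are the $L(m)$, where $m$ is a monomial in the
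$y_t$. The Grothendieck ring is the polynomial ring
\[
K=\Z[z_t\mid t\in\Z],\qquad z_t=[L(y_t)],
\]
and $K(\Cc_Q)=\Z[z_1,\dots,z_\ell]$. One of the two duality functors induces the ring
automorphism $D\colon z_t\mapsto z_{t+\ell}$. Let $W_j[a,b]$ be the class of
$L(\prod_{a\le t\le b,\ i_t=j}y_t)$. These are Kirillov-Reshetikhin classes. For $a<b$
with $i_a=i_b=i$, they satisfy the T-system
\begin{equation}\label{Eq:T}
W_i[a+1,b]\,W_i[a,b-1]=W_i[a,b]\,W_i[a+1,b-1]+\prod_{j\sim i}W_j[a,b].
\end{equation}

By Gautam-Toledano Laredo~\cite{GTL}, applied with $q$ transcendental, $K$ is also the
Grothendieck ring of a monoidal Serre subcategory $\Cc$ of finite-dimensional
$Y$-modules. The identification preserves simple classes and their labels. From now on
$L(m)$ denotes an object of $\Cc$. The shift $p\mapsto p+2r$ corresponds to $\tau_1$.
(Conventions in which it corresponds to $\tau_{-1}$ are converted to ours by the
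automorphism $J(x)\mapsto-J(x)$.) The duals of fundamental modules are given by the same
rule on both sides; see \cite{GW} for the Yangian. Since $L^{**}\cong\tau_{-h^\vee}L$,
we get
\begin{equation}\label{Eq:dual}
[{}^*L]=D[L],\qquad [L^*]=D^{-1}[L],\qquad [\tau_{h^\vee}L]=D^2[L]\qquad(L\in\Cc).
\end{equation}
After twisting $\Cc$ by some $\tau_a$, the modules $L(y_t)$ with $i_t=o$ are the modules
$A_{n-1,n}$, $n\in\Z$. Define integers $n_t$ by $L(y_t)=A_{n_t-1,n_t}$ if $i_t=o$, and
$n_t=n_{t-1}$ otherwise. By Lemma~\ref{Lem:A}, $A_{ij}$ is the composition factor of
highest weight in $A_{j-1,j}\otimes\cdots\otimes A_{i,i+1}$. Therefore
\begin{equation}\label{Eq:AKR}
[A_{n_sn_t}]=W_o[s+1,t]\quad(s\le t),\qquad\text{and}\qquad n_{t+2\ell}=n_t+h^\vee .
\end{equation}

\subsection{Braid symmetries}
Let $\Br$ be the braid group of $\sg$, with generators $\sigma_i$ and half twist
$\delta$. We write $\gamma\le\beta$ if $\gamma^{-1}\beta$ is a positive braid. Define
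$\beta_t\in\Br$ by $\beta_0=1$ and $\beta_t=\beta_{t-1}\sigma_{i_t}$. Then
$\beta_{t+\ell}=\beta_t\delta$. For each $\beta\in\Br$, we have $\beta_t\le\beta$ for
$t\ll0$.

Let $K_v$ be the quantum Grothendieck ring. By \cite{HL,FHOO}, it is a form of the
bosonic extension of type $\sg$. By \cite{KKOP2}, its basis of simple
$(q,t)$-characters is the normalized global basis. This basis specializes at $v=1$ to
the simple classes, by \cite{Nak} in types $\mathrm{ADE}$, by \cite{FHOO} in type
$\mathrm{B}$, and by \cite{FQ} in type $\mathrm{C}$. Hence the results of
\cite{OP,KKOP3} on bosonic extensions take the following form.

\begin{Thm}[{\cite{OP}, \cite[Sections 3 and 4]{KKOP3}}]\label{Thm:braid}
Let $f_i\in K(\Cc_Q)$, $i\in\sI$, be the classes of the fundamental modules attached to
the simple roots. There is an action $\beta\mapsto T_\beta$ of $\Br$ on $K$ by ring
automorphisms, which commute with $D$ and permute the simple classes, such that the
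following hold. We write $T_i=T_{\sigma_i}$.
\begin{enumerate}
\item $T_if_i=Df_i$. If $i\ne j$ and $i\not\sim j$, then $T_if_j=f_j$. If $i\sim j$,
then $T_iT_jf_i=f_j$ and $T_if_j+T_jf_i=f_if_j$. Moreover $T_\delta f_i=Df_{i^*}$.
\item For a reduced word $\bj$ of $w_0$, put
$z^\bj_t=T_{j_1}\cdots T_{j_{t-1}}f_{j_t}$ for $1\le t\le\ell$, and
$z^\bj_{t+\ell}=Dz^\bj_t$. These elements have homogeneous bar-invariant lifts
$\tilde z_t\in K_v$, whose normalized ordered monomials $P(\ba)$,
$\ba\in\Z_{\ge0}^{\oplus\Z}$, form a basis. For $s<t$, the elements $\tilde z_s$ and
$\tilde z_t$ commute up to the power of $v$ given by the scalar product of their weights,
modulo the subalgebra generated by the $\tilde z_u$ with $s<u<t$. There is no correction
term if $t-s>\ell$.
\item There is a unique bar-invariant element
$C(\ba)\in P(\ba)+\sum_{\ba'}v\Z[v]P(\ba')$. Only those $\ba'$ occur which have the
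weight of $\ba$ and are smaller than $\ba$ in both lexicographic orders. The
specializations $c(\ba)$ of the $C(\ba)$ at $v=1$ are the simple classes.
\item For the adapted word, $z^\bj_t=z_t=T_{\beta_{t-1}}f_{i_t}$ and
$c(\ba)=[L(\prod_ty_t^{a_t})]$.
\end{enumerate}
\end{Thm}

We record some standard consequences.

\begin{Lem}\label{Lem:PBW}
Fix $\bj$ as above and $s\in\Z$.
\begin{enumerate}
\item For any interval $I\subset\Z$, the ring $\Z[z^\bj_t\mid t\in I]$ is spanned by the
$c(\ba)$ with $\ba$ supported in $I$.
\item If $\ba$ is supported in $[s,\infty)$, then $c(\ba)$ has degree $a_s$ in $z^\bj_s$.
Its leading coefficient is $c(\ba^\circ)$, where $\ba^\circ$ is $\ba$ with $a_s$ replaced
by $0$.
\item If $\ba$ is supported in $(s+\ell,\infty)$ or in $(-\infty,s-\ell)$, then
$z_s^\bj\,c(\ba)$ is a simple class.
\end{enumerate}
\end{Lem}
\begin{proof}
Assertion (1) and the claim on the degree follow from unitriangularity. For (2), filter
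the algebra generated by the $\tilde z_t$, $t\ge s$, by the degree in $\tilde z_s$. In the
associated graded algebra, $\tilde z_s$ commutes with a homogeneous polynomial in the
later generators up to a power of $v$ depending only on its weight. So the leading
coefficient of $C(\ba)$, normalized by half of this power, is bar-invariant and lies in
$P(\ba^\circ)+\sum v\Z[v]P(\ba')$. It is therefore $C(\ba^\circ)$. In (3), $\tilde z_s$
commutes with $C(\ba)$ up to a power of $v$ in $K_v$ itself, and the same
characterization applies to their normalized product.
\end{proof}

Put $K_{>t}=\Z[z_s\mid s>t]$ and $z_{\beta,i}=T_\beta f_i$. The rings $K^+=K_{>0}$ and
$K^-=\Z[z_s\mid s\le0]$ do not change if $z_s$ is replaced by $z_s^\bj$, by
Theorem~\ref{Thm:braid}~(1). Choose $\bj$ with $j_1=i$ and apply $T_\beta$ to
Lemma~\ref{Lem:PBW}. We obtain the following facts.
\begin{itemize}
\item[(P1)] $T_\beta K^+$ is the polynomial ring in $z_{\beta,i}$ over
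$T_{\beta\sigma_i}K^+$. The leading coefficient of a simple class in $T_\beta K^+$ is a
simple class.
\item[(P2)] $T_{\beta\sigma_i}K^-=(T_\beta K^-)[z_{\beta,i}]$. If $c\in T_\beta K^-$ is a
simple class, then $(Dz_{\beta,i})\,c$ is a simple class which is not in $T_\beta K^-$.
\end{itemize}

\subsection{Braid matrices}\label{Ssec:matrices}
Let $\sG$ be the simply connected Chevalley group of type $\sg$. Let
$\varphi_i\colon SL_2\to\sG$ be the standard homomorphisms, and let $\sN$ be the negative
maximal unipotent subgroup. Put
\[
B_i(z)=\varphi_i\begin{pmatrix}z&1\\-1&0\end{pmatrix}.
\]
For $i\sim j$, a computation in $SL_3$ gives
$B_i(a)B_j(b)B_i(c)=B_j(c)B_i(ac-b)B_j(a)$. By Theorem~\ref{Thm:braid}~(1), there are
therefore unique elements $U(\gamma,\beta)\in\sG(K)$, for $\gamma,\beta\in\Br$, such that
\[
U(\beta,\beta\sigma_i)=B_i(z_{\beta,i}),\qquad
U(\eta,\gamma)U(\gamma,\beta)=U(\eta,\beta).
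\]
They satisfy $U(\eta\gamma,\eta\beta)=T_\eta U(\gamma,\beta)$. By (P1) and (P2),
\begin{equation}\label{Eq:range}
U(\gamma,\beta)\in\sG(T_\gamma K^+\cap T_\beta K^-)\qquad\text{if }\gamma\le\beta .
\end{equation}
Let $\pi_j(g)$ be the diagonal matrix coefficient of $g$ at the highest weight vector of
the $j$-th fundamental representation of $\sG$.

\begin{Lem}\label{Lem:KR}
We have $\pi_j(U(\beta_{a-1},\beta_b))=W_j[a,b]$ for all $j\in\sI$ and $a\le b+1$.
\end{Lem}
\begin{proof}
We use induction on $b-a$. The function $\pi_j$ is invariant on both sides under
$\varphi_i(SL_2)$ for $i\ne j$, and $\pi_j(B_j(z))=z$. So we may assume that $a<b$ and
$i_a=i_b=j$. For $g\in\sG$, consider the $2\times2$ block of $g$ on the two highest weight
spaces of the $j$-th fundamental representation. Its determinant is
$\prod_{k\sim j}\pi_k(g)$ by \cite[Theorem 1.17]{FZ}. Pair this block with the rows
$(1,0),(z_a,1)$ and the columns $(1,0)^{\mathrm T},(z_b,-1)^{\mathrm T}$. With
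$B=B_j(z_a)$ and $B'=B_j(z_b)$, we get
\[
\pi_j(gB')\,\pi_j(Bg)=\pi_j(BgB')\,\pi_j(g)+\prod_{k\sim j}\pi_k(g).
\]
For $g=U(\beta_a,\beta_{b-1})$ this is the recursion \eqref{Eq:T}. Since $K$ is a domain,
the assertion follows.
\end{proof}

Let $\sV$ be the fundamental representation attached to $o$, with highest weight
$\varpi$. It is minuscule. Its set of weights $\Lambda$ is ordered by the relations
$\mu-\alpha_i<\mu$. We call $(\mu,\mu')\in\Lambda^2$ an \emph{$i$-edge} if
$\mu'=\mu-\alpha_i$. There is a weight basis of $\sV$ in which $\varphi_i(g)$ acts by the
matrix $g$ on the two basis vectors of each $i$-edge, and fixes the other basis vectors.
We regard elements of $\sG(K)$ as $\Lambda\times\Lambda$ matrices in this basis.

Put $\bar w=B_{j_1}(0)\cdots B_{j_\ell}(0)$. This lift of $w_0$ does not depend on the
reduced word $\bj$, and
$\bar w^{-1}\varphi_{i^*}(g)^{-1}\bar w=\varphi_i(g^{\mathrm T})$. The map
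\begin{equation}\label{Eq:N}
\C^\ell\to\sN,\qquad(u_1,\dots,u_\ell)\mapsto
\bar w^{-1}B_{j_1}(u_1)\cdots B_{j_\ell}(u_\ell)
\end{equation}
is an isomorphism, because it is the product of all the negative root subgroups in some
order. For the adapted word, it identifies $\C[\sN]$ with $\C\otimes K(\Cc_Q)$ via
$u_t=z_t$. We define
\[
\Gamma(\gamma,\beta)=\bar w^{-1}U(\gamma\delta^{-1},\beta).
\]

\begin{Lem}\label{Lem:Gamma}
For $\gamma,\beta\in\Br$, the following hold.
\begin{enumerate}
\item $\Gamma(\gamma,\beta\sigma_i)=\Gamma(\gamma,\beta)B_i(z_{\beta,i})$ and
$\Gamma(\gamma\sigma_i,\beta)=B_i(D^{-1}z_{\gamma,i})^{\mathrm T}\,\Gamma(\gamma,\beta)$.
\item $\Gamma(\beta,\beta)_{\mu\mu}=1$, and $\Gamma(\beta,\beta)_{\mu\nu}\ne0$ if and only
if $\mu\le\nu$. For an $i$-edge $(\mu,\mu')$ we have
$\Gamma(\beta,\beta)_{\mu'\mu}=D^{-1}z_{\beta,i}$.
\item The rows of $\Gamma(\gamma,\beta)$ and $U(\gamma,\beta)$ indexed by $\varpi$ are equal.
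\item If $x\in K^\Lambda$ satisfies $(U(\beta_t,1)x)_\varpi=0$ for all $t\ll0$, then $x=0$.
\end{enumerate}
\end{Lem}
\begin{proof}
The first formula in (1) is clear. The second follows from
$\gamma\sigma_i\delta^{-1}=\gamma\delta^{-1}\sigma_{i^*}$ and
$z_{\gamma\delta^{-1},i^*}=D^{-1}z_{\gamma,i}$.

The matrix $\Gamma(\beta,\beta)$ is the value of \eqref{Eq:N} at algebraically independent
elements. So it is a generic point of $\sN$, which gives the first sentence of (2). By (1),
$0=\Gamma(\beta\sigma_i,\beta\sigma_i)_{\mu\mu'}=D^{-1}z_{\beta,i}-\Gamma(\beta,\beta)_{\mu'\mu}$.
This proves (2). Assertion (3) follows from (2) and
$\Gamma(\gamma,\beta)=\Gamma(\gamma,\gamma)U(\gamma,\beta)$.

For (4), take $s\ll0$, so that $x'=U(\beta_s,1)x$ has entries in $K_{>s}$. We have
$U(\beta_{s-\ell},1)x=\bar w\,\Gamma(\beta_s,\beta_s)x'$. Hence $x'$ is killed by the row of
$\Gamma(\beta_s,\beta_s)$ indexed by the lowest weight. The entries of this row lie in
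$\Z[z_{s-\ell+1},\dots,z_s]$. They are linearly independent over $\C$, because every nonzero
$\sN$-submodule of $\sV$ contains the lowest weight vector. So they are linearly independent
over $K_{>s}$, and $x'=0$.
\end{proof}

\begin{Prop}\label{Prop:simple}
If $\gamma\le\beta$, every entry of $\Gamma(\gamma,\beta)$ is zero or a simple class.
\end{Prop}
\begin{proof}
Call an element of $K$ \emph{good} if it is zero or a simple class. We have
\begin{equation}\label{Eq:row}
U(\eta,\beta)_{\varpi\nu}=
\begin{cases}
U(\eta\sigma_i,\beta)_{\varpi\nu}&\text{if }i\ne o,\\
z_{\eta,o}\,U(\eta\sigma_o,\beta)_{\varpi\nu}+U(\eta\sigma_o,\beta)_{\varpi-\alpha_o,\nu}
&\text{if }i=o.
\end{cases}
\end{equation}
Suppose that $\eta\sigma_i\le\beta$ and $U(\eta\sigma_i,\beta)_{\varpi\nu}\neq0$. By
\eqref{Eq:range}, this entry is the leading coefficient of $U(\eta,\beta)_{\varpi\nu}$ in
$z_{\eta,i}$. So (P1) and induction give:
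\begin{itemize}
\item[$(*)$] if $\eta\le\gamma\le\beta$ and $U(\eta,\beta)_{\varpi\nu}$ is good, then
$U(\gamma,\beta)_{\varpi\nu}$ is good.
\end{itemize}

We first show that $U(\gamma,\beta)_{\varpi\varpi}$ is good for $\gamma\le\beta$. After
applying $T_\beta^{-1}$, we may assume that $\beta=1$. Then we use Lemma~\ref{Lem:KR} and
$(*)$ with $\eta=\beta_t$, $t\ll0$.

Let $(\mu,\mu')$ be an $i$-edge. The column $\mu'$ of $U(\gamma,\beta\sigma_i)$ is the column
$\mu$ of $U(\gamma,\beta)$. By Lemma~\ref{Lem:Gamma}~(1), the row $\mu'$ of
$\Gamma(\gamma\sigma_i,\beta)$ is the row $\mu$ of $\Gamma(\gamma,\beta)$. Following a chain of
edges from $\varpi$, we find for each $\mu\in\Lambda$ a positive braid $\kappa_\mu$ such that,
for all $\gamma$ and $\beta$,
\[
U(\gamma,\beta)_{\varpi\nu}=U(\gamma,\beta\kappa_\nu^{-1})_{\varpi\varpi},\qquad
\Gamma(\gamma,\beta)_{\mu\nu}=U(\gamma\kappa_\mu^{-1},\beta)_{\varpi\nu}.
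\]
By the first formula, $U(\beta_t,\beta)_{\varpi\nu}$ is good for $t\ll0$. By $(*)$,
$U(\gamma,\beta)_{\varpi\nu}$ is then good for all $\gamma\le\beta$. The second formula
finishes the proof, since $\gamma\kappa_\mu^{-1}\le\gamma$.
\end{proof}

\section{Simple equivariant bundles}\label{Sec:BW}

In this section, we classify the simple objects of the Serre subcategory
$\Coh^Y_\Z X\subset\Coh^YX$ given by the equivariant modules with all $M_i$ in $\Cc$. By
the \emph{top weight space} of a tensor product of simple $Y$-modules, or of one of its
quotients, we mean the $\g$-weight space for the sum of the highest weights. Its dimension
is at most one.

\begin{Lem}\label{Lem:cyclic}
If $[L(m)]\in K_{>t}$, then $L(m)\otimes L(y_t)$ is generated by its top weight space.
\end{Lem}
\begin{proof}
It suffices to show that every simple quotient $L(m')$ is $L(my_t)$. By
Lemma~\ref{Lem:PBW}~(1), all composition factors have classes in $K_{>t-1}$. Compare leading
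coefficients in $z_t$, using Lemma~\ref{Lem:PBW}~(2). This shows that $L(my_t)$ is the only
composition factor whose monomial contains $y_t$. If $m'$ does not contain $y_t$, then
$L(m')\otimes L(y_t)^*$ has class $z_{t-\ell}[L(m')]$. It is simple by
Lemma~\ref{Lem:PBW}~(3), and it is not $L(m)$. This contradicts \eqref{Eq:adj}.
\end{proof}

Let $\Mm$ be the set of formal products $m=\prod_ty_t^{a_t}$ with $a_t\in\Z_{\ge0}$, such that
$a_t=0$ for $t\gg0$ and such that, for $t\ll0$, $a_t$ is $1$ if $i_t=o$ and $0$ otherwise. Put
$m_{>t}=\prod_{s>t}y_s^{a_s}$.

\begin{Thm}\label{Thm:BW}
For each $m\in\Mm$, there is a unique simple object $E(m)$ of $\Coh^Y_\Z X$ with
\[
\Hom(\Oo(n_t),E(m))\cong L(m_{>t})\qquad\text{for all }t\ll0 .
\]
Every simple object of $\Coh^Y_\Z X$ is of this form.
\end{Thm}
\begin{proof}
Let $L$ be a simple module with $[L]\in K_{>t}$. Put $n=n_t$ and
$N=L\otimes\bigoplus_{k\le n}A_{kn}$. Let $N'_k\subset N_k$ be the largest $Y$-submodule not
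meeting the top weight space. By weight considerations, $N'$ is an equivariant submodule. Put
$\bar N=N/N'$. Each $\bar N_k$ with $k\le n$ is nonzero, and its nonzero submodules contain the
top weight space. We have $\bar N_n=L$, and $\bar N_{k-1}$ is a quotient of
$\bar N_k\otimes A_{k-1,k}$. By Lemma~\ref{Lem:cyclic} and descending induction, $\bar N_k$ is
simple. Its monomial is the product of those of $L$ and $A_{kn}$. A submodule of $\bar N$ which
is nonzero in one degree contains $\bar N_k$ for all $k\ll0$. So $\bar N$ defines a simple object
$E_{L,t}$. Taking $L=L(m_{>t})$ with $t\ll0$ proves the existence of $E(m)$.

Now let $E$ be any simple object. Since $E$ is locally free, it is represented by a torsion-free
module $M$ generated by a single piece $M_j$. For $t\ll0$, the class of $M_j\otimes A_{n_tj}$
lies in $K_{>t}$. Choose a simple submodule $L\subset M_{n_t}$. Then $[L]\in K_{>t}$ by
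Lemma~\ref{Lem:PBW}~(1). The induced map $N\to M$ is injective on the top weight spaces, because
$M$ is torsion-free. Hence it is an epimorphism in $\Coh^YX$, and its kernel lies in $N'$. Thus
$E$ maps onto $E_{L,t}$, and so $E\cong E_{L,t}$. This proves the last assertion and the
uniqueness.
\end{proof}

The group $K_0(\Coh^Y_\Z X)$ is a $K$-module. By Lemma~\ref{Lem:Ext} and its proof, the formula
\[
\chi(E,F)=\sum_k(-1)^k[\Ext^k(E,F)]
\]
defines a $K$-valued pairing on it. By \eqref{Eq:dual}, $\chi(ae,bf)=(D^{-1}a)\,b\,\chi(e,f)$
for $a,b\in K$.

\begin{Cor}\label{Cor:K0}
If $e\in K_0(\Coh^Y_\Z X)$ satisfies $\chi(\Oo(n_t),e)=0$ for all $t\ll0$, then $e=0$.
\end{Cor}
\begin{proof}
By Serre vanishing, $\chi(\Oo(n_t),E(m))=[L(m_{>t})]$ for $t\ll0$. For finitely many distinct
$m\in\Mm$ and $t\ll0$, these are distinct simple classes.
\end{proof}

\section{Application to exceptional collections}\label{Sec:exc}

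In this section, we turn the columns of the matrices $\Gamma$ into vector bundles and compute
their Ext groups.

\subsection{The bundles}

\begin{Lem}\label{Lem:tail}
For $\beta\in\Br$ and $\nu\in\Lambda$, there is $m\in\Mm$ such that
$\Gamma(\beta_t,\beta)_{\varpi\nu}=[L(m_{>t})]$ for all $t\ll0$.
\end{Lem}
\begin{proof}
Put $x_t=\Gamma(\beta_t,\beta)_{\varpi\nu}=U(\beta_t,\beta)_{\varpi\nu}$. Apply
Lemma~\ref{Lem:Gamma}~(4) to the column $\nu$ of $U(1,\beta)$. It gives $s$ with
$\beta_s\le\beta$ and $x_s\ne0$. Let $t\le s$. By \eqref{Eq:row}, $x_{t-1}=x_t$ if $i_t\ne o$,
and $x_{t-1}\in z_tx_t+K_{>t}$ if $i_t=o$. Here $x_t\in K_{>t}$. So these elements are all
nonzero, and they are simple classes by Proposition~\ref{Prop:simple}. If $i_t=o$, then
Lemma~\ref{Lem:PBW}~(2) shows that the monomial of $x_{t-1}$ is $y_t$ times that of $x_t$.
\end{proof}

\begin{Def}
We put $E(\beta,\nu)=E(m)$, with $m$ as in Lemma~\ref{Lem:tail}. We denote by $L_{\beta,i}$ the
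simple $Y$-module of class $z_{\beta,i}$.
\end{Def}

\begin{Prop}\label{Prop:mut}
These bundles have the following properties.
\begin{enumerate}
\item $E(\beta_t,\varpi)\cong\Oo(n_t)$ and $E(\beta\delta^2,\nu)\cong E(\beta,\nu)(h^\vee)$.
\item If $\nu$ lies on no $i$-edge, then $E(\beta\sigma_i,\nu)\cong E(\beta,\nu)$.
\item If $(\mu,\mu')$ is an $i$-edge, then $E(\beta\sigma_i,\mu')\cong E(\beta,\mu)$, and there
is an exact sequence in $\Coh^YX$
\begin{equation}\label{Eq:ses}
0\to E(\beta,\mu')\to L_{\beta,i}\otimes E(\beta,\mu)\to E(\beta\sigma_i,\mu)\to0 .
\end{equation}
\end{enumerate}
\end{Prop}
\begin{proof}
The first isomorphism in (1) follows from Lemma~\ref{Lem:KR}, \eqref{Eq:AKR} and
Corollary~\ref{Cor:K0}. Since $\delta^2$ is central and
$z_{\beta\delta^2,i}=D^2z_{\beta,i}$, we have
$\Gamma(\beta_{t+2\ell},\beta\delta^2)=D^2\Gamma(\beta_t,\beta)$. Together with
\eqref{Eq:twist}, \eqref{Eq:dual} and \eqref{Eq:AKR}, this gives the second one.

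Lemma~\ref{Lem:Gamma}~(1) and Corollary~\ref{Cor:K0} give the isomorphisms in (2) and (3), and
the equality
\[
z_{\beta,i}\,[E(\beta,\mu)]=[E(\beta\sigma_i,\mu)]+[E(\beta,\mu')].
\]
So the middle term of \eqref{Eq:ses} has length two, with the indicated composition factors. It
remains to show that $E(\beta,\mu')$ is not a quotient of it. If it were, adjunction would embed
$E(\beta,\mu)$ in ${}^*L_{\beta,i}\otimes E(\beta,\mu')$. For $t\ll0$, the simple class
$U(\beta_t,\beta)_{\varpi\mu}$ would then occur in
$(Dz_{\beta,i})\,U(\beta_t,\beta)_{\varpi\mu'}$. Both matrix entries lie in $T_\beta K^-$ by
\eqref{Eq:range}, so this contradicts (P2).
\end{proof}

\subsection{Computation of Ext groups}

\begin{Prop}\label{Prop:chi}
We have $\chi(E(\gamma,\mu),E(\beta,\nu))=\Gamma(\gamma,\beta)_{\mu\nu}$ for all
$\gamma,\beta\in\Br$ and $\mu,\nu\in\Lambda$.
\end{Prop}
\begin{proof}
Fix $\beta$, and let $Z(\gamma)$ be the matrix of differences between the two sides. By
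Proposition~\ref{Prop:mut} and Lemma~\ref{Lem:Gamma}~(1),
\[
Z(\gamma\sigma_i)=B_i(D^{-1}z_{\gamma,i})^{\mathrm T}Z(\gamma).
\]
The invertible matrices $\Gamma(\gamma,1)$ satisfy the same recursion. Hence
$Z(\gamma)=\Gamma(\gamma,1)Z_0$, where the matrix $Z_0$ does not depend on $\gamma$. For $t\ll0$,
the row $\varpi$ of $Z(\beta_t)$ vanishes, by the definition of $E(\beta,\nu)$ and
Proposition~\ref{Prop:mut}~(1). Now Lemma~\ref{Lem:Gamma}~(3) and (4) give $Z_0=0$.
\end{proof}

\begin{Lem}\label{Lem:nonzero}
Let $L\otimes F'\to F$ be a nonzero morphism in $\Coh^YX$, with $F'$ simple. If
$\Hom(E,F')\ne0$, then the induced map $L\otimes\Hom(E,F')\to\Hom(E,F)$ is nonzero.
\end{Lem}
\begin{proof}
The adjoint morphism $F'\to{}^*L\otimes F$ is nonzero, hence injective. So its composition with
a nonzero map of sheaves $E\to F'$ is nonzero.
\end{proof}

\begin{Thm}\label{Thm:main}
The following hold.
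\begin{enumerate}
\item Let $\gamma\le\beta$. Then $\Ext^{>0}(E(\gamma,\mu),E(\beta,\nu))=0$. The $Y$-module
$\Hom(E(\gamma,\mu),E(\beta,\nu))$ is zero or simple, and its class is
$\Gamma(\gamma,\beta)_{\mu\nu}$.
\item For each $\beta\in\Br$, the vector bundles $E_\mu=E(\beta,\mu)$, $\mu\in\Lambda$, form a
full strong exceptional collection on $X$, in any total order refining that of $\Lambda$. We
have $\Hom(E_\mu,E_\nu)\ne0$ if and only if $\mu\le\nu$. For $\lambda\le\mu\le\nu$, the
composition $\Hom(E_\mu,E_\nu)\otimes\Hom(E_\lambda,E_\mu)\to\Hom(E_\lambda,E_\nu)$ is surjective.
\item The collection for $\beta\sigma_i$ is obtained from the collection for $\beta$ by the right
mutations of the pairs $(E_{\mu'},E_\mu)$, where $(\mu,\mu')$ runs over the $i$-edges.
\end{enumerate}
\end{Thm}
\begin{proof}
(1) By Propositions~\ref{Prop:simple} and \ref{Prop:chi}, only the vanishing needs a proof. Fix
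$E=E(\gamma,\lambda)$. Call $\beta\ge\gamma$ \emph{acyclic} if $\Ext^{>0}(E,E(\beta,\nu))=0$ for
all $\nu$. By Proposition~\ref{Prop:mut}~(1) and Serre vanishing, $\beta\delta^{2n}$ is acyclic for
$n\gg0$. So it suffices to show that $\beta\ge\gamma$ is acyclic whenever $\beta\sigma_i$ is.

By Proposition~\ref{Prop:mut}, we only have to consider $F''=E(\beta,\mu')$ for an $i$-edge
$(\mu,\mu')$. Write \eqref{Eq:ses} as $0\to F''\to L\otimes F'\to F\to0$. Both $F'$ and $F$ belong
to the family for $\beta\sigma_i$. Hence $\Ext^k(E,F'')=0$ for $k\ge2$, and $\Ext^1(E,F'')$ is the
cokernel of the $Y$-linear map
\[
L\otimes\Hom(E,F')\to\Hom(E,F).
\]
The target is zero or simple, because $\beta\sigma_i$ is acyclic. If $\Hom(E,F')\ne0$, the map is
nonzero by Lemma~\ref{Lem:nonzero}, hence surjective. If $\Hom(E,F')=0$, then
$\chi(E,F'')=-[\Hom(E,F)]$. This class is zero or simple, by Propositions~\ref{Prop:simple} and
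\ref{Prop:chi}, so $\Hom(E,F)=0$. In both cases the cokernel vanishes.

(2) By (1) and Lemma~\ref{Lem:Gamma}~(2), the $E_\mu$ form a strong exceptional collection with
the stated nonzero Hom spaces. The compositions are nonzero by Lemma~\ref{Lem:nonzero}, applied to
the evaluation $\Hom(E_\mu,E_\nu)\otimes E_\mu\to E_\nu$. They are surjective because their targets
are simple.

By Proposition~\ref{Prop:mut}, the triangulated subcategory of $D^b(\Coh X)$ generated by the
collection does not depend on $\beta$. So it contains $\Oo(n)$ for all $n\in\Z$, and its right
orthogonal is zero. A subcategory generated by an exceptional collection is admissible. Therefore
it is the whole category.

(3) The surjection in \eqref{Eq:ses} induces a nonzero map
$L_{\beta,i}\to\Hom(E(\beta,\mu),E(\beta\sigma_i,\mu))$. By (1), it is a map between simple modules,
so it is an isomorphism. Thus the surjection is the evaluation map, and \eqref{Eq:ses} is the
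sequence defining the mutation.
\end{proof}

\subsection{Consequences}

\begin{Cor}\label{Cor:CQ}
For $\mu\le\nu$, the module $\Hom(E(\delta,\mu),E(\delta,\nu))$ is the simple object of $\Cc_Q$
whose class is the $(\mu,\nu)$-minor. On an $i$-edge it is the fundamental module of class
$f_{i^*}$. For $\beta\in\Br$, the class of $\Hom(E(\beta\delta,\mu),E(\beta\delta,\nu))$ is the
image of this minor under $T_\beta$. Distinct braids give distinct indexed collections of vector
bundles.
\end{Cor}
\begin{proof}
The matrix $\Gamma(\delta,\delta)$ is the value of \eqref{Eq:N} at $(z_1,\dots,z_\ell)$, and
$\Gamma(\beta\delta,\beta\delta)=T_\beta\Gamma(\delta,\delta)$. With Theorem~\ref{Thm:main} and
Lemma~\ref{Lem:Gamma}~(2), this proves the first three assertions.

By Theorem~\ref{Thm:lift}, the underlying bundles determine their equivariant structures. Every
$i\in\sI$ labels some edge, so the collection for $\beta\delta$ determines all the simple classes
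$T_\beta f_i$. These determine their lifts to the global basis, and hence the action of $\beta$ on
the bosonic extension. That action is faithful by \cite{KKOP4}.
\end{proof}

Recall that a Markov number is a member of a positive integer solution of
$a^2+b^2+c^2=3abc$. Their appearance on $\PP^2$ is due to Rudakov~\cite{Rud}.

\begin{Cor}\label{Cor:Markov}
Let $\g=\mathfrak{sl}_3$. The simple modules in the $\Br$-orbit of a fundamental module are the Hom
spaces between neighbors in the mutations of Beilinson's collection on $\PP^2$. Their dimensions are
exactly the numbers $3m$, where $m$ is a Markov number.
\end{Cor}
\begin{proof}
Label the vertices so that the adapted word is $(1,2,1)$, and take $o=1$. By
Proposition~\ref{Prop:mut}, the collection for $\delta$ consists of three consecutive line bundles.
The first assertion now follows from Theorem~\ref{Thm:main}~(3) and Corollary~\ref{Cor:CQ}.

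The dimensions of the three Hom spaces in this collection are $3,3,6$, and they satisfy
$a^2+b^2+c^2=abc$. By Lemma~\ref{Lem:Gamma}, the elements $\sigma_1^{\pm1},\sigma_2^{\pm1}$ act on the
unordered triple of dimensions by the moves $c\mapsto ab-c$, and all three moves occur. By Markov's
theorem, we obtain all Markov triples multiplied by $3$. Finally, the Hom space between the two outer
members of a collection becomes a Hom space between neighbors after applying $\sigma_1$.
\end{proof}

\end{document}
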